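\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\title{Unbounded Outer Billiards Orbits\\ on Polygons with Many Sides}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\startproof{\medskip\noindent{\bf Proof: }}
\def\endproof{$\spadesuit$\par\medskip}
\def\Q{\mathbf{Q}}
\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\half{\tfrac12}
\def\eps{\varepsilon}
\def\sgn{\operatorname{sgn}}

\begin{document}
\maketitle

\section*{Preface}

Schwartz proved that outer billiards has unbounded orbits on every irrational kite. The orbits he found form a set of area zero, and his method is tied to one family of quadrilaterals. In this paper we construct, for every $n\ge 6$, a convex $n$-gon whose unbounded orbits fill an open set, apart from countably many lines. The proof makes no use of a computer.

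\section{Introduction}

\subsection{History of the Problem}

Let $P$ be a convex polygon. The {\it outer billiards map\/} sends a point $q\notin P$ to $2v-q$, where $v$ is the vertex such that the ray from $q$ through $v$ supports $P$ and has $P$ on its right. Every point outside a countable union of lines has a well-defined orbit in both directions. The same rule makes sense for other convex shapes. The {\it Moser--Neumann question\/} [{\bf N}], [{\bf M}] asks whether an orbit can be unbounded. The following is known.

\begin{itemize}
\item Orbits are bounded for sufficiently smooth shapes of positive curvature, by Moser [{\bf M}] and Douady [{\bf D}].
\item Orbits are bounded for quasirational polygons [{\bf VS}], [{\bf Ko}], [{\bf GS}], in particular for triangles. Genin [{\bf G}] proved the same for trapezoids.
\item Schwartz found unbounded orbits on the Penrose kite [{\bf S1}], and then on all irrational kites [{\bf S2}]. His Erratic Orbits Theorem produces a Cantor set of them, less a countable subset, inside a discrete family of lines. For the Penrose kite he showed that the union of all unbounded orbits has Hausdorff dimension $1$ [{\bf S3}].
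\item Dolgopyat and Fayad [{\bf DF}] found an open set of unbounded orbits for the half-disk.
\item Sorrentino [{\bf So}] recently found unbounded orbits for $C^1$-generic centrally symmetric strictly convex shapes.
\end{itemize}

We know of no polygon in the literature, other than a kite, that has been shown to have an unbounded orbit.

\subsection{The Main Result}

\begin{theorem}[Main]
For every $n\ge 6$ there are a convex $n$-gon $P$ and a nonempty open set $U\subset\R^2-P$ with the following property. Every point of $U$ outside a countable union of lines has a well-defined orbit that is unbounded in both directions. One can take $P$ arbitrarily close to a square.
\end{theorem}

In particular, the unbounded orbits of a polygon can have positive area. Together with [{\bf S2}], which supplies the case $n=4$, we get

\begin{corollary}
For every $n\ge 4$, except possibly $n=5$, some convex $n$-gon has an unbounded outer billiards orbit.
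\end{corollary}

One would like to know that almost every $n$-gon with $n\geq 4$ has unbounded orbits. We do not prove this. Our polygons have an axis of symmetry and a pair of parallel sides, and they lie in one-parameter families. The construction needs at least six sides, so it leaves the pentagon open.

\subsection{The Network}

As in [{\bf S2}], we restrict the dynamics to an invariant discrete family of horizontal lines, where it becomes an infinite interval exchange. Also as in [{\bf S2}], we record displacements by their integer coordinates. This is a higher rank version of Schwartz's arithmetic graph.

Our polygons are rectangles whose left and right sides bulge slightly. On a large scale, every long orbit follows a periodic network of straight lines. For a suitable choice of the horizontal lines, each edge of the network can be traversed in only one direction. No orbit can follow one line of the network for long. These two facts restrict the {\it connections}, the orbit segments that join two discontinuities. We then use Keane's idea [{\bf Ke}] that the boundary of an invariant set must consist of connections. A counting argument shows that if all orbits were bounded, there would be a connection of a kind we have excluded.

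\subsection{Organization of the Paper}

In \S 2 we define the polygons and compute a return map. In \S 3 we describe the network. In \S 4 we prove the Switching Lemma, which forces orbits to change lines. In \S 5 we prove the Connection Lemma. In \S 6 we deduce the Main Theorem.

\section{The Return Map}

\subsection{The Polygons}
\label{polygons}

Our discrete data are an odd integer $m>0$, an integer $p\ge2$, and numbers $g_j\in\{1,2\}$ and $o_j\in\{0,\half\}$ for $j=1,\dots,p$. Call $j$ {\it right\/} if $o_j=0$ and {\it left\/} otherwise. We require $g_1=1$, $o_1=0$, and
$$
h_R=m-\sum_{j\ \rm right}g_j\ge0;\qquad h_L=m-\sum_{j\ \rm left}g_j\ge 0.
$$
Given small numbers $\theta_1>\dots>\theta_p>0$, put
$$
\eps_j=g_j\theta_j;\qquad e_j=(\eps_j,g_j);\qquad u=1-\sum\eps_j;\qquad h=h_R+h_L .
$$

The polygon $P$ is symmetric about the $x$-axis. Its bottom side joins the points $(\pm u/4,-m/2)$. From the right endpoint, the boundary follows the vectors $e_j/2$ for the right indices $j$ in increasing order, and then a vertical segment of length $h_R$. From the left endpoint, it follows the vectors $(-\eps_j,g_j)/2$ for the left indices, and then a vertical segment of length $h_L$. This polygon is convex. It has $2p+2$ sides that are not vertical.

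Given $n\ge 6$, we choose the data as follows.
\begin{itemize}
\item If $n$ is odd, let $p=(n-3)/2$ and let all indices be right. Take $g_j=1$, except that $g_p=2$ when $p$ is even. Let $m=\sum g_j$.
\item If $n$ is even and $n\ne8$, let $p=(n-2)/2$. Choose an odd $m$ with $m+1\le p\le 2m$. Write $m$ twice as a sum of $1$s and $2$s, using $p$ terms in all. One sum gives the right indices and the other gives the left ones.
\item If $n=8$, let $m=3$, $p=2$ and $g_1=g_2=1$. Index $2$ is left.
\end{itemize}
In each case $P$ has $n$ sides. We have $h_R=0$ unless $n=8$, when $h_R=2$.

\subsection{The Model}

Let $V_0=(-u,2m)$ and $V_j=V_{j-1}-e_j$, so that $V_p=(-1,h)$. Let $Z_j$ be the cylinder $\R^2/\Z V_j$. Put
\begin{equation}
\label{ell}
\ell_j(x,y)=\frac{\theta_jy-x}{W_j};\quad W_j=1-\sum_{l>j}\eps_l+\theta_jH_j;\quad H_j=h+\sum_{l>j}g_l .
\end{equation}
Then $\ell_j(e_j)=0$ and $\ell_j(V_j)=1$. Let $[t]_o=\lfloor t+o\rfloor+\half-o$. This is an odd function of $t\notin o+\Z$. Define
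$$
S_j(z)=z+[\ell_j(z)]_{o_j}\,e_j .
$$
We leave $S_j$ and $S_j^{-1}$ undefined on the {\it singular lines\/} $\ell_j\in o_j+\Z$. Away from these lines, $S_j$ is a bijection $Z_j\to Z_{j-1}$. We write
$$
Q(z)=S_1\circ\dots\circ S_p(z)=z+\sum c_j(z)e_j ,
$$
where $c_j(z)$ is the coefficient used by $S_j$.

A {\it row\/} is a strip $\R\times(km,km+m)$ with $k\in\Z$. Let $\rho:Z_0\to Z_0$ reflect each row in its center line. Define $\tau:Z_p\to Z_p$ by
$$
\tau(x,Y)=(-x,\ Y+h_R\sgn x);\qquad 0<|x|<\half .
$$
Its singular lines are $x\in\half\Z$. Finally, let
$$
\Pi=Q^{-1}\rho\,Q;\qquad F=\tau\,\Pi .
$$

\subsection{The Return Lemma}

Let $\Sigma=\{|y|<m/2\}-P$. Define $\iota:\Sigma\to Z_0$ and $\Theta:\Sigma\to Z_p$ by
$$
\iota(x,y)=\pm(x-u/4,\ m/2-y);\qquad \Theta=Q^{-1}\iota .
$$
The sign is $+$ to the right of $P$ and $-$ to the left. The map $\iota$ carries $\Sigma$ injectively onto a neighborhood of one end of $Z_0$, less the row boundaries. In $Z_p$ this is the upper end.

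The next result is a version of the pinwheel description of outer billiards in [{\bf S2}] and [{\bf S4}]. Those works do not allow parallel sides, so we give a proof.

\begin{lemma}[Return]
Let $\theta_1<u/2m$. Every well-defined orbit that meets $\Sigma$ returns to it in both directions, and $\Theta$ conjugates the first return map to $F$.
\end{lemma}

\startproof
Reflection in the $x$-axis reverses time, so we only consider forward orbits. Let $q_0\in\Sigma$ and $q_{k+1}=2v_k-q_k$. Put $w_k=\varsigma_k(q_k-v_k)$, where the signs $\varsigma_k$ alternate and $\varsigma_0=+$ exactly when $q_0$ is to the right of $P$. Then $w_0$ is in the upper half-plane, and
\begin{equation}
\label{walk}
w_{k+1}=w_k+\varsigma_k(v_{k+1}-v_k).
\end{equation}
While $w_k$ stays in the upper half-plane, $v_k$ is the vertex with a support line parallel to $w_k$, on the right or left of $P$ according to $\varsigma_k$. So $w_k$ turns counterclockwise, moves left by at least $u/2$ at each step, and leaves the half-plane at some first time $T$. Since $w_{k-1}=\varsigma_k(q_k-v_{k-1})$, the $x$-axis separates $w_{k-1}$ from $w_k$ exactly when $q_k\in\Sigma$. Hence $q_T$ is the first return.

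Extend $w_0,\dots,w_{T-1}$ to a bi-infinite sequence by Equation \ref{walk}. For $k<0$ let $v_k$ be the bottom right or top left vertex, and for $k\ge T$ let it be the top right or bottom left vertex, according to $\varsigma_k$.

Let $f_1,\dots,f_t$ be twice the non-horizontal sides, directed upward and listed counterclockwise by direction. This list consists of $e_1,\dots,e_p$, the vertical vectors, and the mirror images of $e_p,\dots,e_1$. Let $\psi_i$ be the linear functional that vanishes on $f_i$ and equals $1$ on $V_0-f_1-\dots-f_i$. The sequence $\psi_i(w_k)$ changes sign once, from negative to positive, at a time that is nondecreasing in $i$. Let $k_i$ be the first $k$ such that $\psi_i(w_k)>0$ and $v_k$ is on the same side of $P$ as $f_i$. Then $k_l\le k_i+1$ for $l<i$, and
$$
w_k=w^0_k-\sum_l\max(k-k_l+1,0)\,f_l/2 ,
$$
where $w_k^0$ is an arithmetic progression with difference $V_0/2$. Define
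$$
w^i_k=w^0_k-\sum_{l\le i}(k-k_l+1)f_l/2 .
$$
For $k=k_i$, the vector $w^i_k-w_k$ is a nonnegative combination of the $f_l$ with $l>i$. For $k=k_i-2$ it is a nonnegative combination of those with $l\le i$. Hence $\psi_i(w^i_{k_i-2})<0<\psi_i(w^i_{k_i})$. Since $\psi_i(w_k^i)$ grows by $\half$ at each step, we get
\begin{equation}
\label{slip}
w_k^{i-1}=w_k^i+[\psi_i(w^i_k)]_o\,f_i\qquad\text{whenever }\varsigma_k=+ .
\end{equation}
Here $o=0$ for a right side and $o=\half$ for a left side.

Fix such a $k$, and let a bar denote reflection in the $y$-axis. The first $p$ cases of Equation \ref{slip} say that $w_k^p=Q^{-1}(w_k^0)$. The vertical sides, followed by the bar, give $\tau$. The last $p$ cases are mirror images of the first $p$. Therefore $\overline{w^t_k}=Q\tau Q^{-1}(w^0_k)$. Finally,
$$
w_{-1}=\varsigma_0(q_0-v_{-1});\qquad w_T=\varsigma_T(q_T-v_T),
$$
and $\varsigma_T=-$ exactly when $q_T$ is to the right of $P$. Substituting the corner vertices gives $w_k^0\equiv\rho\,\iota(q_0)$ and $\overline{w_k^t}\equiv\iota(q_T)$ mod $V_0$.
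\endproof

\subsection{Choosing the Slopes}
\label{slopes}

We make the following choices in order.

Call $\alpha\in\R$ {\it good\/} if the points $2\alpha,4\alpha,\dots,2N_0\alpha$ meet every open interval of length $1/100$ in $\R/2m\Z$. This is an open condition, and each irrational is good once $N_0$ is large. Fix $N_0$ so that the good numbers have density greater than $1-1/p$.

Let $M$ be an integer, large in terms of $n$ and $N_0$. Put $k_p=1$, and for $j<p$ put
$$
k_j=MK_j;\qquad K_j=2\prod_{j<a\le b}(k_a+k_b)\prod_{j<a<b}(k_a-k_b).
$$
In particular $k_j\ge Mk_{j+1}$. Given $\kappa>0$, let $\kappa_j=k_j\kappa$. We define $\theta_p,\dots,\theta_1$ in turn by requiring
\begin{equation}
\label{lock}
\ell_j\Big((0,1)+\sum_{l>j}\kappa_le_l\Big)=\kappa_j .
\end{equation}
Explicitly,
\begin{equation}
\label{theta}
\theta_j=\frac{\kappa}{1-b_j\kappa}\Big(k_j-\sum_{l>j}(k_j-k_l)\eps_l\Big);\quad b_j=k_jh+\sum_{l>j}(k_j-k_l)g_l .
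\end{equation}
We also define
\begin{equation}
\label{alpha}
\alpha_1=1+\frac{W_1}{\theta_1};\qquad \alpha_j=\alpha_1+\frac{k_j}{(k_1-k_j)\theta_1}\quad(j\ge2).
\end{equation}
Each $\alpha_j$ is a rational function of $\kappa$ with a simple pole at $0$. So it is a nonconstant affine function of $1/\kappa$, up to an error that tends to $0$. Hence all the $\alpha_j$ are good for an open set of values of $1/\kappa$ of positive lower density. We choose a transcendental $\kappa$ with this property, small in terms of $M$. As $\kappa\to0$, the polygon converges to a rectangle, which we may turn into a square by an affine map.

\medskip\noindent
{\bf Constants:} The constants in the notation $O(\cdot)$ depend only on $n$ and $N_0$. In particular they do not depend on $M$. The letter $C$ denotes positive constants that may depend on $M$, but not on $\kappa$. For example, $\theta_j=\kappa_j(1+O(\kappa_1))$.

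\begin{lemma}
\label{independent}
The numbers $1,\eps_1,\dots,\eps_p$ are linearly independent over $\Q$.
\end{lemma}

\startproof
It suffices to prove this for the rational functions in Equation \ref{theta}. The function $\theta_p$ is not constant. If $j<p$ then $b_j\ge k_j/2$. At $\kappa=1/b_j$, all the $\eps_l$ with $l>j$ are therefore $O(1/M)$. So $\theta_j$ has a pole there, and the later functions do not.
\endproof

\section{The Network}

\subsection{States and Traces}

Fix $\sigma\in(1/5,1/4)$. All our constants are independent of $\sigma$. The {\it level\/} of $z$ is the second coordinate of $Q(z)$. Let $\delta(z)$ be this level minus the height of the center of its row. A {\it state\/} is a pair $(z,s)\in Z_p\times\{\pm1\}$ with $\delta(z)\in s\sigma+\Z$. We call $s$ its {\it side}. The map $F(z,s)=(Fz,-s)$ acts on the states. In \S 3 and \S 4 we consider only {\it regular\/} orbits, those that never meet a singular line.

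The move from $z$ to $z'=\Pi z$ is a {\it passage\/} on side $s$. On side $+$, a passage starts at a level in $\half+\sigma+\Z$ and ends in the same row, at a level in $\half-\sigma+\Z$. In all cases
\begin{equation}
\label{passage}
z'=z-(0,2\delta)+\sum\lambda_je_j;\qquad\lambda_j=c_j(z)-c_j(z').
\end{equation}
By induction on $j$, the two arguments of $[\,\cdot\,]_{o_j}$ differ by $O(\kappa_1)$, and so $|\lambda_j|\le1$.

Along an orbit, let $\Lambda_j$ be the running total of the numbers $s\lambda_j$. Represent each point $z$ or $z'$ as $(x,Y)$ with $|x|<\half$. The quantity $sx$ mod $1$ is unchanged when we apply $\tau$ and switch sides, and it has the lift
\begin{equation}
\label{lift}
X=X_0+\sum\eps_j\Lambda_j .
\end{equation}
We call $(X,Y)$ the {\it trace}. The map $(z,s)\to(-z,-s)$ commutes with $F$ and sends $(X,Y)$ to $(X,-Y)$. This symmetry lets us assume $s=+$ when convenient.

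Equation \ref{lock} and downward induction on $j$ give, for $|x|\le1$ and all $Y$,
\begin{equation}
\label{count}
c_j(x,Y)=[\kappa_jY-x+O(\kappa_j)]_{o_j}.
\end{equation}
Indeed, $c_l=\kappa_lY+O(1)$ and $\ell_j(e_l)=O(\kappa_j)$ for $l>j$, while $W_j=1+O(\kappa_j)$.

Accordingly, the {\it $(j,s)$-lines\/} are the lines
$$
\kappa_jY-sX+o_j\in\Z .
$$
We call $j$ the {\it index\/} and $s$ the {\it side\/} of such a line. The union of all these lines is the {\it network}. Its crossing points are {\it junctions}, and they cut the lines into {\it edges}. In the coordinates $(X,\kappa Y)$ the network is $\Z^2$-periodic and independent of $\kappa$. So the height of each edge lies between $C^{-1}/\kappa$ and $C/\kappa$.

We always measure the distance to a line vertically. Equations \ref{passage} and \ref{count} give two rules for a passage on side $s$.
\begin{itemize}
\item[(a)] If $j$ is the first index with $\lambda_j\ne0$, then both traces are within $O(1)$ of a $(j,s)$-line.
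\item[(b)] If neither trace is within $O(1)$ of a $(j,s)$-line, then $\Lambda_j$ changes by the signed number of $(j,s)$-lines crossed from left to right.
\end{itemize}

\begin{lemma}
\label{junctions}
Two lines with indices greater than $j$ can meet only where $K_j\kappa Y\in\Z$. A junction with $X\in\half\Z$ lies on a $(j,+)$-line if and only if it lies on a $(j,-)$-line. Any other junction lies on exactly two lines, and they have different indices.
\end{lemma}

\startproof
The first two statements are immediate from the equations of the lines. Two lines with the same index meet only where $X\in\half\Z$. If three lines with different indices meet, and $j$ is the least index, then $\kappa_jY\in\Z$ by the first statement. Again $X\in\half\Z$.
\endproof

\subsection{The Cell Lemma}

\begin{lemma}[Cell]
There is a constant $r=O(1)$ with the following property. If some trace of an orbit is farther than $r$ from the network, then the orbit is periodic, all the $\Lambda_j$ are constant, and $Y$ varies by $O(1)$.
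\end{lemma}

\startproof
Let $(x_t,Y_t,s_t)$ be the next $2m+1$ states. By rule (a), if $r$ is large then $X$ is constant during this time, and each $c_j$ depends only on the side. Thus
$$
Y_{t+1}=Y_t-2\delta_t+h_R\sgn x_t;\qquad\delta_t\equiv Y_t+a(s_t)\pmod m
$$
for two constants $a(\pm)$. Since $x_{t+1}=-x_t$, the difference $s_{t+1}\delta_{t+1}-s_t\delta_t$ is constant mod $m$. It is also an integer. As $m$ is odd, we get $\delta_{t+m}=-\delta_t$. Hence $Y_{2m}=Y_0$.
\endproof

\subsection{The Ratchet Lemma}

From now on we consider orbits that stay within $r$ of the network. Choose $r'=O(1)$ much larger than $r$. The {\it zone\/} of a junction $v=(X_v,Y_v)$ consists of the points with $|Y-Y_v|\le r'$ that lie within $r$ of a line through $v$.

A trace outside the zones is within $r$ of a unique edge, say of a $(j,s)$-line. We say that the orbit is {\it on\/} this edge. Since $k_i\ge2k_{i+1}$ for all $i$, the trace is at least $r'/4$ from every other line. By rules (a) and (b), while the orbit is on the edge only $\Lambda_j$ can change, and only in passages on side $s$. Apart from $c_j$ on side $s$, the coefficients $c_i$ are constant on each side.

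A {\it $j$-step\/} is a passage in which $\lambda_j\neq 0$ and all other $\lambda_i$ vanish. Let $\bar x$ and $N$ be the averages of $x$ and $c_j$ over its two ends. The images of these ends under $S_j\cdots S_p$ lie on one vertical line, on opposite sides of $\ell_j=N$. Hence the two levels lie on opposite sides of the {\it threshold}
\begin{equation}
\label{threshold}
\frac{1}{\theta_j}\Big(\bar x+\sum_{l>j}c_l\eps_l+N(W_j+\eps_j)\Big)+\sum_{i<j}c_ig_i .
\end{equation}
The sign of $\lambda_j$ is the sign of $\delta$.

\begin{lemma}[Ratchet]
While an orbit stays on an edge of a $(j,s)$-line, $\Lambda_j$ cannot decrease by $m$. If $\Lambda_j$ increases by $m$, then the thresholds of its steps are at distance less than $\sigma$ from $\half+\Z$.
\end{lemma}

\startproof
Take $s=+$. The possible values of $X$ form a progression with difference $\eps_j$. Each segment between consecutive values has a threshold, and consecutive thresholds differ by $g_j$. Let $\phi$ be their common distance to $\half+\Z$. Since $g_j$ is prime to $m$, among any $m$ consecutive thresholds there is one at distance $(m-1)/2+\phi$ from the nearest row center. A step across this segment needs $|\delta|>(m-1)/2+\phi$. But
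$$
-\frac{m-1}2+\sigma\le\delta\le\frac{m-1}2+\sigma .
$$
So the step must have $\delta>0$, and it requires $\phi<\sigma$.
\endproof

Thus an orbit can {\it traverse\/} an edge, from the zone at one end to the zone at the other, only from left to right. Between consecutive traversals it stays in an {\it enlarged zone}, defined with $r'+O(1)$ in place of $r'$.

\subsection{The Junction Lemma}

\begin{lemma}[Junction]
While an orbit stays in an enlarged zone, each $\Lambda_j$ varies by $O(1)$.
\end{lemma}

\startproof
Let $v$ be the junction. Call a trace {\it $j$-central\/} if $|X-X_v|\le r''\kappa_j$. We choose $r''=O(1)$ so large that all traces in the enlarged zone are $1$-central, and that those which are close to a line of index $j$, in the sense of rules (a) and (b), are $j$-central.

We claim that for suitable $a_j\in\{0,1\}$, the quantity
$$
\Lambda_j^*=\Lambda_j-a_j\mathbf 1_{X>X_v}
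$$
changes only in passages with a $j$-central end. If no line of index $j$ contains $v$, take $a_j=0$. Otherwise we use Lemma \ref{junctions}. If $X_v\in\half\Z$, rule (b) gives the claim with $a_j=1$. The same is true if $v$ lies on two lines with the same side, because passages on the other side do not move $X$. If $v$ lies on two lines with different indices and opposite sides, rule (a) gives the claim with $a_j=0$.

It follows that $R_j=\sum_{l\ge j}\eps_l\Lambda_l^*$ changes only in passages with a $j$-central end, and then by $O(\kappa_j)$.

We show by induction that $\Lambda_1,\dots,\Lambda_{j-1}$ have the same values at all $j$-central times. Assume this for $j$. Between successive $(j+1)$-central times, both $X$ and $R_{j+1}$ change by $O(\kappa_{j+1})$. By Equation \ref{lift}, so does $\eps_j\Lambda_j$. Since $M$ is large, $\Lambda_j$ does not change. This completes the induction.

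Equation \ref{lift} now shows that $R_j$ varies by $O(\kappa_j)$ over the $j$-central times, and hence over all times. The same then holds for $\eps_j\Lambda_j^*=R_j-R_{j+1}$.
\endproof

\section{The Switching Lemma}

\subsection{The Main Result}

A {\it layer\/} is a strip between two consecutive horizontal lines $K_1\kappa Y\in\Z$. Across a layer, $\kappa_1Y$ increases by $M$.

\begin{lemma}[Switching]
No orbit traverses consecutive edges of a single line all the way across a layer.
\end{lemma}

Suppose that some orbit does so, along a $(j,s)$-line. By symmetry we take $s=+$. We treat $j\ge2$ and $j=1$ separately.

In both cases we use the following computation. Suppose $c_1(z)=N\pm\half$ with $N\in\Z$. Since $g_1=1$, the line $\ell_1=N$ meets the vertical line through $Q(z)$ at height
\begin{equation}
\label{B}
B\pm\half;\qquad B=\frac1{\theta_1}\Big(x+\sum_{l>1}c_l\eps_l\Big)+N\alpha_1 .
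\end{equation}
The level of $z$ is above this height for the sign $+$ and below it for the sign $-$. The passage switches $c_1$ between $N+\half$ and $N-\half$ exactly when its level crosses this height.

\subsection{Lines of Index at Least Two}

By Lemma \ref{junctions}, inside the layer our line meets only lines of index $1$, and it avoids $X\in\half\Z$. Across each of these junctions $X$ changes by $O(\kappa_j)$ and $\Lambda_j$ by $O(1)$. Hence $\Lambda_1$ has the same value, say $0$, on all the edges. The remaining $\Lambda_i$ are constant.

By Equation \ref{threshold}, the $j$-steps made with $\Lambda_1=0$ have thresholds
$$
\omega+c_1+g_ji;\qquad i\in\Z ,
$$
where $i$ numbers the consecutive segments of $X$ and $\omega$ is constant. By the Ratchet Lemma, $\omega$ is at distance less than $\sigma$ from an integer $\omega_0$.

Our line meets the $(1,+)$-line $\kappa_1Y-x=N$ at
$$
x=\frac{k_jN}{k_1-k_j}+{\rm const}.
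$$
This happens inside the layer for at least $M-3$ consecutive integers $N$. Near this junction, as long as $\Lambda_1=0$, the Junction Lemma and Equation \ref{B} give
$$
B=N\alpha_j+{\rm const}+O(1/M)
$$
on side $+$. Since $m$ is odd and $\alpha_j$ is good, we can choose an even $N$ and an $E\in m\Z$ such that
$$
|B-E|<1/50;\qquad E+m-1\equiv\omega_0+N\pmod 2 .
$$
We examine this junction.

A change of $\Lambda_1$ from $0$ to $-1$ would require the level to rise across a height close to $E-\half$. A change from $1$ to $0$ would require it to rise across a height close to $E+\half$. Neither is possible within one row, because a passage on side $+$ goes from $\half+\sigma+\Z$ to $\half-\sigma+\Z$. The orbit leaves with $\Lambda_1=0$, so $\Lambda_1$ never changes at this junction.

The orbit therefore crosses each segment of $X$ near the junction by a $j$-step with $\delta>0$. By the congruence, one of these steps has its threshold at distance less than $\sigma$ from $E+m-1+c_1-N$. There are two cases.

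If $c_1=N-\half$, this step starts at a level at least $E+m-\frac32+\sigma\ge E-\half+\sigma$. This exceeds $B-\half$, which contradicts the value of $c_1$.

If $c_1=N+\half$, the step starts at level $E+m-\half+\sigma$. So it ends at level $E+\half-\sigma<B+\half$. Then $\Lambda_1$ changes, and again we have a contradiction.

\subsection{Lines of Index One}

Inside the layer, the orbit passes $M-1$ junctions with $X\in\Z$ and $\kappa_1Y=N\in\Z$. Lines of higher index do not meet $X\in\Z$ inside a layer. So these junctions lie only on lines of index $1$, and the vector $(d,d')=\sum_{l>1}c_le_l$ is the same near all of them, on both sides. Equation \ref{B} becomes
$$
B=x/\theta_1+\beta_N;\qquad\beta_N=d/\theta_1+N\alpha_1 .
$$

By the Ratchet Lemma, on side $+$ near the $N$th junction we have $B\equiv\phi_N$ mod $1$ with $|\phi_N|<\sigma$. From this junction to the next one on our list, the orbit passes $O(1)$ other junctions, and $X$ increases by about $1$. So $x$ changes by $-1+O(\kappa_2)$ plus a multiple of $\theta_1$. Equation \ref{ell} gives $\alpha_1\equiv(1+O(\kappa_2))/\theta_1$ mod $1$. Hence
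$$
\phi_{N+1}-\phi_N=O(1/M).
$$
Since $\alpha_1$ is good, we can choose $N$ and $E\in m\Z$ so that $\beta=\beta_N-E$ satisfies $|2\beta-\phi_N|<\sigma$. Put $\chi=\phi_N-\beta$. Then $|\beta\pm\chi|<\sigma$. We will show that the orbit cannot go straight through this junction $v$.

Near $v$ we use the coordinates $(\nu,y)$ given by
$$
X-X_v=\theta_1(\nu+\chi);\qquad y=Y+d'+N-E .
$$
Here $\nu\in\Z$. A passage on side $s$ starts with $y\in s\sigma+\Z$ and ends with $y\in-s\sigma+\Z$. Put $c=c_1-N$. We have $c=\half$ when $y>s\nu+s\chi+\beta$, and $c=-\half$ otherwise. Since $|\beta\pm\chi|<\sigma$, this says that $c=\half\sgn(y-s\nu)$. The local dynamics is therefore as follows.
\begin{itemize}
\item A passage preserves $s\nu+c$ and reflects $y+c$ in the center of its row.
\item Between passages, $y$ increases by $s\,h_R\sgn(\nu+\chi)$, and $s$ changes sign.
\end{itemize}
Consider the operation that reverses time, negates $(\nu,y)$ and keeps the sides. It preserves the first rule. It preserves the second rule when $\nu\ne0$.

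A passage between $\nu$ and $\nu+1$ on side $s$ carries $y+c$ across $s(\nu+\half)$. If $\nu\equiv0$ or $-1$ mod $m$, this height is at distance $\half$ from a row boundary. In that case there is exactly one such passage on each side, and it increases $\nu$.

Choose a multiple $\nu_0=O(1)$ of $m$ beyond the enlarged zone. Our orbit makes the passage from $-\nu_0-1$ to $-\nu_0$ on side $+$. Later it makes the passage from $-1$ to $0$, on some side $s_0$. Apply the operation above to this portion of the orbit. The result starts with the passage from $0$ to $1$ on side $s_0$, and ends with the passage from $\nu_0$ to $\nu_0+1$ on side $+$. Our orbit also makes this last passage. Since the dynamics is invertible, our orbit enters and leaves $\nu=0$ on the same side.

We check directly that this is false. By the symmetry $(y,s)\to(-y,-s)$, take $s_0=+$. The entering passage ends with $y=1-m-\sigma$. The two leaving passages start from $(s,y)=(+,m-1+\sigma)$ and $(-,1-m-\sigma)$. If $h_R=0$, the orbit leaves at once on side $-$. Otherwise $m=3$ and $h_R=2$, and the next three states are
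$$
\begin{array}{llll}
(-,-\sigma),&(+,-4+\sigma),&(-,-2-\sigma)&\quad\text{if }\chi>0;\\[2pt]
(-,-4-\sigma),&(+,-2+\sigma),&(-,-2-\sigma)&\quad\text{if }\chi<0.
\end{array}
$$
(A regular orbit has $\chi\neq0$.) Again it leaves on side $-$. This contradiction completes the proof of the Switching Lemma.

\section{The Connection Lemma}

\subsection{Lengths}

Given a regular orbit segment, let $L_{j,s}$ be the total height of the $(j,s)$-edges it traverses, counted with multiplicity. Put $L_j=L_{j,+}+L_{j,-}$ and $L=\sum L_j$. We write $a\lesssim b$ to mean
$$
a\le b+C(\kappa L+1/\kappa),
$$
and $a\approx b$ to mean $a\lesssim b\lesssim a$.

There are at most $C\kappa L$ traversals. Traversing an edge of index $j$ increases $g_j\Lambda_j$ by the height of the edge, up to an error at most $C$. The incomplete edges at the two ends contribute at most $C/\kappa$. So the results of \S 3 give
\begin{equation}
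\label{lengths}
g_j\,\Delta\Lambda_j\approx L_j;\qquad\Delta Y\approx\sum_j(L_{j,+}-L_{j,-}).
\end{equation}

Two lines of the same index $j\ge2$ meet only on the boundaries of layers. So, by the Switching Lemma, an orbit traverses at most $C$ edges of index $j$ in succession. The same bound holds for $(1,s)$-edges with $s$ fixed. Therefore, for some $\gamma>0$ independent of $\kappa$,
\begin{equation}
\label{mixing}
L_j\lesssim(1-\gamma)L\quad(j\ge2);\qquad L_{1,\pm}\lesssim(1-\gamma)L .
\end{equation}

\subsection{Connections}

The map $F$ is a composition of the {\it elementary maps\/} $S_j$, $\rho$, $S_j^{-1}$ and $\tau$. We follow orbits through these intermediate stages too. The map $\rho$ has no singular points at the levels we use. A {\it connection\/} is a finite orbit that starts on a singular line of some elementary map, just after that map, and runs until it first arrives on a singular line of the next map to be applied. Call $\sigma$ {\it generic\/} if $\sigma\notin\Q(\kappa)$.

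\begin{lemma}[Connection]
The following holds for generic $\sigma$, with bounds independent of $\sigma$.
\begin{enumerate}
\item The two ends of a connection belong to the same elementary map.
\item There is an $R_0$ such that every connection of $S_2$ with its ends on opposite sides stays in $|Y|<R_0$.
\item For each $R$, the connections that contain a state with $|Y|\le R$ have a bounded number of steps.
\end{enumerate}
\end{lemma}

\startproof
A connection is a one-sided limit of regular orbit segments. We extend these to include their first and last passages, and use the limiting values of $X$, $Y$ and $c_l$.

Consider an end that belongs to $S_j^{\pm1}$. Let $(x,Y)$ be the start of its passage in the case of $S_j$, and the finish in the case of $S_j^{-1}$. The point $(x,Y)+\sum_{l>j}c_le_l$ lies on a line $\ell_j=N\in\half\Z$, and its second coordinate $y$ lies in $\pm s\sigma+\half\Z$. By Equation \ref{ell},
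$$
x=\theta_j(y-NH_j)+\sum_{l>j}(N-c_l)\eps_l-N .
$$
We have $N=\kappa_jY+O(1)$ and $c_l=\kappa_lY+O(1)$. Hence
\begin{equation}
\label{ends}
X\equiv\pm\sigma\theta_j+\sum_lA_l\eps_l\pmod{\half\Z};\qquad A_l=w_{jl}\,sY+O(1).
\end{equation}
Here $A_l\in\Q$, and the $w_{jl}$ are constants with $g_jw_{jj}=1+O(\kappa_1)$ and $w_{jl}=O(\kappa_1)$ for $l\ne j$. At an end that belongs to $\tau$ we have $X\in\half\Z$.

By Equation \ref{lift}, the values of $X$ at the two ends differ by an element of $\Q(\kappa)$. So they have the same coefficient of $\sigma$. This proves Statement 1.

For $\tau$, Lemma \ref{independent} gives $\Delta\Lambda_l=0$ for all $l$. Then $L\approx0$, and so $L\le C/\kappa$. For $S_j^{\pm1}$, mark the final end with primes and put $D=s'Y'-sY$. Lemma \ref{independent} gives $\Delta\Lambda_l=w_{jl}D+O(1)$. By Equation \ref{lengths},
\begin{equation}
\label{pure}
L\approx L_j\approx D;\qquad L_l\approx0\quad(l\ne j).
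\end{equation}

If $j\ge2$, Equations \ref{mixing} and \ref{pure} give $\gamma L\lesssim0$. Since $\kappa$ is small, $L\le C/\kappa$. So $|D|$ and the variation of $Y$ are both at most $C/\kappa$. When $s'=-s$ we have $|D|=|Y+Y'|$, and Statement 2 follows.

Now let $j=1$, and suppose that the connection contains a state with second coordinate $Y_0\in[-R,R]$. Apply Equations \ref{lengths} and \ref{mixing} to the parts before and after this state. Since $L_l\approx0$ for $l\ge2$, we get
$$
L\approx D\le 2R+|Y-Y_0|+|Y'-Y_0|\lesssim2R+(1-\gamma)L .
$$
Hence $L\le C(R+1/\kappa)$.

In all cases of Statement 3, then, $L$ is bounded. By Equation \ref{lengths}, applied to subsegments, $Y$ and the variations of the $\Lambda_l$ are bounded along the connection. These bounds allow only a bounded number of states. By invertibility, a connection cannot repeat a state. This proves Statement 3.
\endproof

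\section{Proof of the Main Theorem}

\subsection{Bounded Orbits}

Fix a generic $\sigma$. The states form a locally finite union of horizontal intervals. If we orient them by $X$, then $F$ is an interval exchange with locally finitely many discontinuities. Invariance under $F$ is always understood up to a countable set. A {\it block\/} is an invariant finite union of bounded intervals.

We use the classical decomposition of a finite interval exchange into periodic and minimal components [{\bf KH}, \S 14.5]. It implies the following: {\it If a forward or backward orbit is defined for all time and is not periodic, then its closure is an invariant finite union of nondegenerate intervals.}

\begin{lemma}
\label{block}
Let $J$ be an open interval of states that meets no connection. If some regular point of $J$ has a bounded forward or backward orbit, then $J$ lies in a block.
\end{lemma}

\startproof
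Suppose that the point is periodic. Take the maximal interval around it whose points have the same itinerary. The orbit of this interval is a block. Its endpoints reach singular lines in both directions, so they lie on connections. Hence the interval contains $J$.

Otherwise, restrict $F$ to a large bounded set and complete it to a finite interval exchange. We see that the closure of the bounded half-orbit is a block. The orbit of a boundary point of this block consists of boundary points as long as it is defined. It cannot be periodic, since then the nearby points would be periodic too. As the boundary is finite, each boundary point lies on a connection. So again the block contains $J$.
\endproof

\subsection{The Barrier Lemma}

Say that an {\it $R$-barrier\/} is an invariant set of states, with finitely many boundary points, which contains $\{Y\le R\}$ and on which $Y$ is bounded above. In the next proof we count signed boundary points along a line. This is in the spirit of the Hadwiger invariants, which are applied to outer billiards for a different purpose in [{\bf BKRT}].

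\begin{lemma}[Barrier]
If $R$ is large then there is no $R$-barrier, for any generic $\sigma$.
\end{lemma}

\startproof
Let $f$ be the indicator function of a barrier, transported to all the intermediate stages. At each stage $f$ equals $1$ near the lower end of the cylinder, equals $0$ near the upper end, and has finitely many jumps. Let $f_+$ and $f_-$ be its right and left limits with respect to $X$.

The singular set of $S_2$ is a single line $\ell_2=N$ in the cylinder. The points on it that belong to side $+$ form $g_2$ progressions with difference $e_2$. Let $A$ be the sum of the jumps $f_+-f_-$ at these points, just before $S_2$ is applied. Let $A'$ be the corresponding sum just after.

Points just to the left of the line move by $(N+\half)e_2$, and points just to the right move by $(N-\half)e_2$. So the jump after $S_2$ at $z+(N+\half)e_2$ equals $f_+(z+e_2)-f_-(z)$. Summing over $z$ and telescoping,
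$$
A'-A=\sum_z\big(f_+(z+e_2)-f_+(z)\big)=-g_2\ne0 .
$$

On the other hand, jumps are preserved along orbits, and there are only finitely many. So each nonzero term of $A'$ starts a connection, and each nonzero term of $A$ ends one. These connections lie in $Y\ge R-O(1)$. By Statements 1 and 2 of the Connection Lemma, both of their ends belong to $S_2$ and to side $+$. They match the terms of the two sums, so $A=A'$. This is a contradiction.
\endproof

\subsection{The End of the Proof}

Choose $R$ as in the Barrier Lemma, and so large that $\Theta(\Sigma)$ contains every regular state with $Y>R$. Choose an integer $R'$ such that $\Sigma'=\Sigma\cap\{|x|<R'\}$ contains all points of $\Sigma$ that $\Theta$ maps into $\{Y\le R\}$. The points of $\Sigma$ at heights in $\pm\sigma+\Z$ correspond to states for the parameter $\sigma$.

We now let $\sigma$ vary. By Statement 3 of the Connection Lemma, the points of $\Sigma'$ that lie on connections, for generic $\sigma$, are contained in finitely many non-horizontal lines defined over $\Q(\kappa)$. Add the lines on which $\Theta|_{\Sigma'}$ is undefined, and the non-horizontal lines bounding $\Sigma'$. Choose an open interval $I\subset(1/5,1/4)$ such that no two of these lines cross at a height in $\pm I+\Z$. They cut the part of $\Sigma'$ at these heights into finitely many open trapezoids.

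For such a trapezoid $\Delta$ and a generic $\sigma\in I$, let $\Delta_\sigma$ be the image under $\Theta$ of the corresponding horizontal slice. Call $\Delta_\sigma$ {\it trapped\/} if it lies in a block. We need two observations.

First, for a given generic $\sigma$, the slices cannot all be trapped. If they were, consider the union of their blocks with $\{Y\le R\}$. By the Return Lemma, $\Theta(\Sigma)$ is invariant. So a regular state with $Y\le R$ either lies in one of the blocks, or has its whole orbit outside $\Theta(\Sigma)$ and hence in $\{Y\le R\}$. The union would be an $R$-barrier.

Second, if $\Delta_{\sigma_0}$ is trapped then so is $\Delta_\sigma$ for all generic $\sigma$ near $\sigma_0$. The proof of Lemma \ref{block} gives a block whose boundary points lie on connections. These points, the discontinuities of $F$, and the endpoints of $\Delta_{\sigma_0}$ all have coordinates $X=a+b\sigma_0$ with $a,b\in\Q(\kappa)$. The map $F$ translates $X$ by elements of $\Q(\kappa)$. The statement that the block is invariant and contains $\Delta_{\sigma_0}$ amounts to finitely many equalities and strict inequalities among such numbers. Since $\sigma_0$ is generic, the equalities hold identically in $\sigma$. The inequalities persist nearby.

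If each $\Delta$ were trapped for a dense set of generic $\sigma\in I$, the second observation would give a generic $\sigma$ for which all are trapped. This contradicts the first observation. So there are a trapezoid $\Delta$ and an open interval $I'\subset I$ such that $\Delta_\sigma$ is not trapped for any generic $\sigma\in I'$.

Let $U$ be the part of $\Delta$ corresponding to $I'$. Remove the horizontal lines where $\sigma$ is not generic, and the lines where the outer billiards orbit or the $F$-orbit is undefined. These are countably many lines. By Lemma \ref{block}, each remaining point has an $F$-orbit that is unbounded in both directions. By the Return Lemma, the same is true of its outer billiards orbit. This proves the Main Theorem.

\section{References}

\begin{description}
\item[{[BKRT]}] A. Belyi, A. Kanel-Belov, P. Rukhovich and V. Timorin, {\it Aperiodic points for outer billiards}, arXiv:2311.09643.
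\item[{[D]}] R. Douady, {\it Th\`ese de troisi\`eme cycle}, Universit\'e Paris 7 (1982).
\item[{[DF]}] D. Dolgopyat and B. Fayad, {\it Unbounded orbits for semicircular outer billiard}, Ann. Henri Poincar\'e {\bf 10} (2009) 357--375.
\item[{[G]}] D. Genin, {\it Regular and chaotic dynamics of outer billiards}, Ph.D. thesis, Penn State (2005).
\item[{[GS]}] E. Gutkin and N. Sim\'anyi, {\it Dual polygonal billiards and necklace dynamics}, Comm. Math. Phys. {\bf 143} (1992) 431--449.
\item[{[KH]}] A. Katok and B. Hasselblatt, {\it Introduction to the Modern Theory of Dynamical Systems}, Cambridge University Press (1995).
\item[{[Ke]}] M. Keane, {\it Interval exchange transformations}, Math. Z. {\bf 141} (1975) 25--31.
\item[{[Ko]}] R. Ko\l odziej, {\it The antibilliard outside a polygon}, Bull. Polish Acad. Sci. Math. {\bf 37} (1989) 163--168.
\item[{[M]}] J. Moser, {\it Stable and Random Motions in Dynamical Systems}, Annals of Math. Studies {\bf 77}, Princeton University Press (1973).
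\item[{[N]}] B. H. Neumann, {\it Sharing ham and eggs}, Iota, Manchester University (1959).
\item[{[S1]}] R. E. Schwartz, {\it Unbounded orbits for outer billiards I}, J. Mod. Dyn. {\bf 1} (2007) 371--424.
\item[{[S2]}] R. E. Schwartz, {\it Outer Billiards on Kites}, Annals of Math. Studies {\bf 171}, Princeton University Press (2009); arXiv:0709.1229.
\item[{[S3]}] R. E. Schwartz, {\it Outer billiards on the Penrose kite: compactification and renormalization}, J. Mod. Dyn. {\bf 5} (2011); arXiv:1102.4635.
\item[{[S4]}] R. E. Schwartz, {\it Outer billiards and the pinwheel map}, J. Mod. Dyn. {\bf 5} (2011); arXiv:1004.3025.
\item[{[So]}] A. Sorrentino, {\it Unbounded orbits in $C^1$-generic centrally symmetric strictly convex outer billiards}, arXiv:2610.06418.
\item[{[VS]}] F. Vivaldi and A. Shaidenko, {\it Global stability of a class of discontinuous dual billiards}, Comm. Math. Phys. {\bf 110} (1987) 625--640.
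\end{description}

\end{document}
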